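\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{example}{Example}

\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sn}{\mathfrak{S}_n}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[The principal component is not normal]{Lowest alternants and the non-normality of the principal component of the Hilbert scheme of points}
\author{Claude}
\date{Autonomous unpublished manuscript}

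\begin{abstract}
We prove that the principal, or smoothable, component of the Hilbert scheme of $n$ points in $\C^d$ is not normal if $d \ge 3$ and $n \ge 244$. We also prove that the ideal generated by the alternating polynomials in $n$ points of $\C^d$ is not radical if $d \ge 3$ and $n \ge 6$. As corollaries, Haiman's polygraph theorem fails in every dimension greater than two, and the principal component of the variety of commuting triples of large matrices is not normal.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Fix $n$, $d \in \N$ and let $R = \C[t_1,\ldots,t_d]$. The Hilbert scheme $\Hilb^n(\C^d)$ parametrizes the ideals of codimension $n$ in $R$. Its \emph{principal component} $H_{n,d}$ is the closure of the locus of ideals of $n$ distinct points, taken with its reduced structure. If $d \le 2$ then $H_{n,d}$ is the whole Hilbert scheme and is smooth. For larger $d$ it is singular in general, and it is a basic open problem to decide whether it is always normal. The known results are reviewed in Section~\ref{sec:background}.

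The problem is closely tied to one about alternating polynomials. Let $S$ be the ring of polynomial functions of $n$ points $y_1, \ldots, y_n \in \C^d$. The symmetric group $\Sn$ acts on $S$ by permuting the points.

\begin{definition}{\ }
\begin{itemize}
\item[(i)] A \emph{family} is a set $D = \{u_1,\ldots,u_n\}$ of $n$ distinct monomials in $R$. Its \emph{degree} is $\sum_k \deg u_k$. Its \emph{alternant}, defined up to sign, is $\Delta_D = \det\bigl(u_k(y_i)\bigr) \in S$.
\item[(ii)] Let $J$ be the ideal of $S$ generated by all the alternants. For $i<j$, let $I_{ij}$ be the ideal of the diagonal $y_i = y_j$.
\end{itemize}
\end{definition}

On the way to proving the $n!$ conjecture, Haiman \cite{HaimanPolygraphs} deduced from his polygraph theorem that if $d=2$ then
\begin{equation}\label{eq:Haiman}
J^m = \bigcap_{i<j} I_{ij}^m
\end{equation}
for all $m \in \N$. He proposed in \cite[\S 5.2]{HaimanPolygraphs} that this part of the theory should extend to every $d$; see also \cite[\S 18.4]{MillerSturmfels}. The case $m=1$ of~\eqref{eq:Haiman} says that $J$ is radical. If~\eqref{eq:Haiman} holds for all $m$ then the blow-up of $J$ is normal, and hence so is its quotient by $\Sn$, which is $H_{n,d}$.

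We show that both normality and~\eqref{eq:Haiman} fail in every dimension $d \ge 3$.

\begin{theorem}\label{thm:normal}
If $d \ge 3$ and $n \ge 244$ then $H_{n,d}$ is not normal.
\end{theorem}

\begin{theorem}\label{thm:radical}
If $d \ge 3$ and $n \ge 6$ then $J^m \ne \bigcap_{i<j} I_{ij}^m$ for every $m \ge 1$. In particular, $J$ is not radical.
\end{theorem}

The bound on $d$ is sharp in both theorems. We do not claim that the bounds on $n$ are sharp.

\begin{example}
Let $d = 3$ and $n = 6$. Write $[ijkl]$ for the alternant of $\{1,t_1,t_2,t_3\}$ in the points $y_i,y_j,y_k,y_l$. The product
\[ [1234]\,[1256]\,[3456] \]
vanishes whenever two of the six points coincide, since any two indices share a bracket. We shall see in Section~\ref{sec:radical} that it is not in $J$.
\end{example}

Our starting point is an idea of Paget and Wildon \cite{PagetWildon}. They find the extremal constituents of a plethysm by pushing a family of sets or multisets down until it is closed, and then antisymmetrizing it. The alternants span a plethysm, and the same process leads to the alternants of least degree. These lowest alternants generate the degree zero part of a graded coordinate ring of $H_{n,d}$. To prove Theorem~\ref{thm:normal} we construct $244$ points in $\C^3$ which, up to translation and scaling, are determined by the ratios of their lowest alternants infinitesimally but not globally. By Zariski's Main Theorem this is incompatible with normality. Theorem~\ref{thm:radical} combines the least degree of an alternant with a sign argument modelled on \cite[Proposition 5.5]{PagetWildon}.

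Section~\ref{sec:alternants} sets up the lowest alternants and proves a criterion for non-normality. The points are constructed in Section~\ref{sec:config}. We prove the first case of Theorem~\ref{thm:normal} in Section~\ref{sec:first} and the remaining cases in Section~\ref{sec:general}. Theorem~\ref{thm:radical} is proved in Section~\ref{sec:radical}, using only Lemma~\ref{lemma:lowest}. Section~\ref{sec:corollaries} gives applications to polygraphs, to the boundary of $H_{n,d}$, and to commuting and secant varieties.

\section{Background on the principal component}\label{sec:background}

The results closest to ours are the following.
\begin{itemize}
\item[(i)] $\Hilb^n(\C^2)$ is smooth and irreducible; see Fogarty \cite{Fogarty}.
\item[(ii)] $H_{n,d}$ is the blow-up of $(\C^d)^n/\Sn$ along the ideal generated by products of two alternants; see Haiman \cite{HaimanCatalan} for $d=2$, and Ekedahl and Skjelnes \cite{EkedahlSkjelnes} in general.
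\item[(iii)] $H_{n,3}$ is normal for $n \le 7$; see Hu \cite{Hu}.
\item[(iv)] $H_{9,8}$ is not Cohen--Macaulay; see Lee \cite{Lee}. This disproves another conjecture of Haiman, but does not decide normality.
\end{itemize}

More is known about the Hilbert scheme as a whole. Iarrobino \cite{Iarrobino} proved that it is reducible if $d \ge 3$ and $n$ is large, by counting the ideals that lie between two consecutive powers of a maximal ideal. Cartwright, Erman, Velasco and Viray \cite{CEVV} found its components for $n \le 8$. Jelisiejew \cite{JelisiejewPathologies} showed that for $d=16$ it satisfies Murphy's law up to retraction. These results do not decide the normality of the reduced variety $H_{n,d}$. We know of no earlier counterexample, in any dimension, to normality or to~\eqref{eq:Haiman}. The attributions in this section and in the introduction are given from memory, and our proofs do not depend on them.

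Several of our tools come from this literature. Shrinking a set of points to the origin, so as to obtain an ideal of the kind considered by Iarrobino, is a method used in \cite{CEVV} and by Erman and Velasco \cite{ErmanVelasco}. The rigidity condition in Definition~\ref{defn:rigid} is an analogue, for reduced schemes, of Jelisiejew's condition of trivial negative tangents \cite{JelisiejewElementary}. Our configuration extends an interpolation lattice of Chung and Yao \cite{ChungYao}, also known as a star configuration.

\section{Alternants and the Hilbert scheme}\label{sec:alternants}

Let $R_j$ be the space of forms of degree $j$ in $R$, and let $R_{<j}$ and $R_{\le j}$ be the spaces of polynomials of degree less than $j$ and at most $j$. In this section $n \ge 2$, and $j$ is defined by
\[ \dim R_{<j} < n \le \dim R_{\le j}. \]

\subsection{Lowest families}
The alternants form a basis for the alternating polynomials in $S$, and $\Delta_D$ is homogeneous of the same degree as $D$. Homogenizing to a common degree $e$ with a new variable $t_0$ turns a family into a multiset family of shape $(e^n)$, in the sense of \cite{PagetWildon}. The corresponding alternants span $\bigwedge^n \Sym^e \C^{d+1}$. We need the exchange argument of \cite[\S 4.1]{PagetWildon} only in the form that keeps track of the power of $t_0$.

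Say that a family is \emph{lowest} if it contains every monomial of degree less than $j$, and all its other members have degree $j$. A lowest family is closed under taking divisors.

\begin{lemma}\label{lemma:lowest}
The families of least degree are exactly the lowest families. Their alternants are invariant under simultaneous translation of $y_1,\ldots,y_n$.
\end{lemma}

\begin{proof}
A family that is not lowest omits a monomial of smaller degree than one of its members, and exchanging the two reduces the degree. All lowest families have the same degree, so the first claim follows.

The derivative of $\Delta_D$ under translation in the direction of the $a$th coordinate is a sum of determinants. In each of these one member $u$ of $D$ is replaced with $\partial u/\partial t_a$. If $D$ is closed under taking divisors then $\partial u/\partial t_a$ is zero or a scalar multiple of another member of $D$, so every summand vanishes.
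\end{proof}

\subsection{Charts}\label{subsec:charts}
Let $D$ be a family closed under taking divisors. The ideals $\mathfrak{a}$ for which $D$ is a basis of $R/\mathfrak{a}$ form an affine open subset of $\Hilb^n(\C^d)$. Its coordinate ring is generated by the functions $c_{u,w}$ defined by
\[ w \equiv \sum_{u \in D} c_{u,w}\, u \pmod{\mathfrak{a}}, \]
where $w$ runs over the monomials not in $D$ (see \cite[Chapter 18]{MillerSturmfels}). If $\mathfrak{a}$ is the ideal of distinct points $y_1,\ldots,y_n$, then Cramer's rule gives
\begin{equation}\label{eq:Cramer}
c_{u,w} = \pm \Delta_{(D \setminus \{u\}) \cup \{w\}}/\Delta_D .
\end{equation}
Conversely, each ratio $\Delta_{D'}/\Delta_D$ is the determinant of the matrix expressing $D'$ in the basis $D$, and so is a polynomial in the $c_{u,w}$. Hence $H_{n,d}$ has an affine open subset with coordinate ring
\[ B_D = \C[\,\Delta_{D'}/\Delta_D : \text{$D'$ a family}\,]. \]
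If $f \in S$ is symmetric then $f\Delta_D$ is alternating, so $f \in B_D$. The field of fractions of $B_D$ is therefore the field of all symmetric rational functions.

Now let $D$ be lowest. By Lemma~\ref{lemma:lowest}, the grading of $B_D$ by total degree is non-negative, and its degree zero part is generated by the ratios $\Delta_{D'}/\Delta_D$ with $D'$ lowest. We call these the \emph{lowest ratios}.

\subsection{A criterion for non-normality}
A \emph{configuration} is a set $Z$ of $n$ points of $\C^d$. We order it arbitrarily when evaluating an alternant. A tangent vector at $Z$ is a tuple $v = (v_y)_{y \in Z}$ of vectors in $\C^d$. Given $v$, and given $f \in R$ and $y \in Z$, we write $\partial f(y)$ for the derivative of $f$ at $y$ in the direction~$v_y$. A \emph{homothety} is a map $y \mapsto \lambda y + y_0$ with $\lambda \in \C^\times$ and $y_0 \in \C^d$.

\begin{definition}\label{defn:rigid}
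Let $Z$ be a configuration and let $V(Z)$ be the space of polynomials in $R_{\le j}$ that vanish on $Z$.
\begin{itemize}
\item[(i)] We say that $Z$ is \emph{admissible} if the evaluation map $R_{\le j} \to \C^Z$ is surjective and its restriction to $R_{<j}$ is injective. Equivalently, $\Delta_D(Z) \ne 0$ for some lowest family $D$.
\item[(ii)] A tangent vector $v$ at $Z$ is \emph{vertical} if for each $f \in V(Z)$ there exists $g \in R_{<j}$ such that $\partial f(y) = g(y)$ for all $y \in Z$.
\item[(iii)] We say that $Z$ is \emph{rigid} if for each vertical $v$ there exists $\alpha \in \C$ such that $v_y + \alpha y$ is independent of $y \in Z$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lemma:vertical}
Let $D$ be a lowest family with $\Delta_D(Z) \ne 0$. If every lowest ratio has zero derivative along a tangent vector $v$ at $Z$, then $v$ is vertical.
\end{lemma}

\begin{proof}
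The polynomials $f_w = w - \sum_{u \in D} c_{u,w}(Z)\,u$, for $w \notin D$ a monomial of degree~$j$, form a basis of $V(Z)$. The identity $w(y_i) = \sum_{u} c_{u,w}\,u(y_i)$ holds wherever $\Delta_D \ne 0$. Differentiating it along $v$ gives
\[ \partial f_w(y) = \sum_{u \in D} \dot{c}_{u,w}\, u(y) \qquad \text{for all $y \in Z$}, \]
where $\dot{c}_{u,w} \in \C$ is the derivative of $c_{u,w}$ along $v$. If $\deg u = j$ then $c_{u,w}$ is, up to sign, a lowest ratio, by~\eqref{eq:Cramer}. So only terms with $\deg u < j$ remain.
\end{proof}

We use Zariski's Main Theorem in the following form (see \cite[III, \S 9]{Mumford}). Let $\pi : Y \to X$ be a birational morphism of irreducible varieties, with $X$ normal. Then the set $Y^\circ$ of points isolated in their fibres is open, and $\pi$ restricts to an open immersion on $Y^\circ$. It follows that a point of $Y^\circ$ is the only point of its fibre. Indeed, the morphism $(\pi|_{Y^\circ})^{-1} \circ \pi$, defined on $\pi^{-1}(\pi(Y^\circ))$, is the identity on a dense open subset, and hence everywhere.

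We also use the fact that if a graded domain $B$ is normal then so is its degree zero part $B_0$. This holds because a fraction of $B_0$ that is integral over $B_0$ lies in $B$ and is homogeneous of degree zero.

\begin{proposition}\label{prop:criterion}
Let $Z$ and $Z'$ be admissible configurations such that $V(Z) = V(Z')$. Suppose that $Z$ is rigid and that no homothety sends $Z$ to~$Z'$. If $D$ is a lowest family with $\Delta_D(Z) \ne 0$, then $B_D$ is not normal.
\end{proposition}

\begin{proof}
Put $B = B_D$. By Lemma~\ref{lemma:lowest}, $\Delta_D$ is a form on the quotient of the vector space $(\C^d)^n$ by simultaneous translations. Let $U$ be the affine open subset $\Delta_D \ne 0$ of the projectivization of this quotient, and let $Y = U/\Sn$. The points of $Y$ are the configurations with $\Delta_D \ne 0$, up to homothety. The lowest ratios are regular on $Y$, so they define a dominant morphism
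\[ \pi : Y \to \Spec B_0. \]

The evaluation maps $R_{\le j} \to \C^n$ for $Z$ and $Z'$ are surjective and have the same kernel, so they differ by an invertible matrix. Hence the lowest alternants of $Z'$ are a fixed non-zero multiple of those of $Z$. Thus $Z$ and $Z'$ give two distinct points in one fibre of $\pi$.

By Lemma~\ref{lemma:vertical} and rigidity, the map $U \to \Spec B_0$ has injective differential at each ordering of $Z$. These points are therefore isolated in their fibre. Since $U \to Y$ is finite, $Z$ is isolated in its fibre of $\pi$. In particular $\dim Y = \dim B_0$, and so every regular function $\gamma$ on $Y$ is algebraic over $B_0$.

Suppose that $B$ is normal. Given $\gamma$, choose a non-zero $b \in B_0$ such that $b\gamma$ is integral over $B_0$. Since $b\gamma$ is a symmetric rational function, it lies in the field of fractions of $B$, and hence in $B$. It has degree zero, so $b\gamma \in B_0$. Therefore $\pi$ is birational. As $B_0$ is normal, Zariski's Main Theorem shows that $Z$ is the only point of its fibre, a contradiction.
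\end{proof}

\section{A configuration of $244$ points}\label{sec:config}

In this section and the next, $d=3$ and $n = 244$. We have $\dim R_{<10} = \binom{12}{3} = 220$ and $\dim R_{10} = \binom{12}{2} = 66$, so $j = 10$. The configuration will consist of the $220$ triple intersections of twelve planes, together with two more points on each plane.

\subsection{Choice of planes and points}
Fix non-collinear points $o, p_1, q_1 \in \C^3$. Let $\ell_1 \in R_{\le 1}$ be an equation of the plane $\Pi_1$ through them, and let
\[ \cQ = \bigl\{ \ell \in R_{\le 1} : \ell(o)\ell(p_1) + \ell(o)\ell(q_1) + \ell(p_1)\ell(q_1) = 0 \bigr\}. \]
This is a quadric of rank $3$ in the $4$-dimensional space $R_{\le 1}$. It is irreducible, lies in no hyperplane, and contains no non-zero constant.

For $2 \le c \le 12$ we shall choose a non-zero $\ell_c \in \cQ$, and points $p_c$, $q_c$ on the plane $\Pi_c$ defined by $\ell_c$. These choices are parametrized by an irreducible variety, namely a product of eleven copies of an affine-space bundle over $\cQ \setminus \{0\}$.

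Put $P_c = \{p_c,q_c\}$ for $1 \le c \le 12$. Let $E$ be the set of $2$-subsets of $\{1,\ldots,12\}$ and let $E_c$ consist of those not containing $c$. Let $\one \in \C^{E_c}$ be the all-ones vector. For $a \ne c$, $z \in P_a$ and $w \in P_c$, let $\sigma_{z,w} \in \C^{E_c}$ have entry $\ell_b(w)/\ell_b(z)$ at $\{a,b\}$ for each $b \ne a,c$, and entry $0$ at the pairs not containing~$a$.

\begin{lemma}\label{lemma:general}
The choices can be made so that the following hold.
\begin{itemize}
\item[(i)] Any four of $1, \ell_1, \ldots, \ell_{12}$ are linearly independent.
\item[(ii)] The $25$ points $o$, $p_c$, $q_c$ are distinct, and each lies on exactly one of the twelve planes.
\item[(iii)] For each $c$, the vector $\one$ and the $44$ vectors $\sigma_{z,w}$ with $w \in P_c$ are linearly independent in $\C^{E_c}$.
\item[(iv)] For each $c$, if $\theta$ is a linear functional on $R_{\le 1}$ and $\beta, \beta' \in \C$ satisfy
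\[ \theta(\ell_b) + \beta\, \frac{\ell_b(p_c)^2}{\ell_b(q_c)} + \beta'\, \frac{\ell_b(q_c)^2}{\ell_b(p_c)} = 0 \qquad \text{for all $b \ne c$,} \]
then $\theta = 0$ and $\beta = \beta' = 0$.
\end{itemize}
\end{lemma}

\begin{proof}
Each condition, together with the non-vanishing of its denominators, is open. It is therefore enough to satisfy the conditions one at a time, and for one $c$ at a time. Since $\cQ$ is irreducible and lies in no hyperplane, (i) and (ii) hold for general choices.

Fix $c$ and let $M = \{2,\ldots,12\} \setminus \{c\}$, so that $|M|$ is $10$ or $11$. Any set of at most ten linearly independent rational functions on $\cQ$ remains linearly independent on restriction to general points $\ell_b$, $b \in M$. We use this twice.

For (iii), suppose first that $c \ne 1$. Choose $\ell_c$ general. A general line in $\Pi_c$ is skew to the line $p_1q_1$, so we may choose $p_c$ and $q_c$ such that $p_1,q_1,p_c,q_c$ are not coplanar. Evaluation at these four points then gives coordinates on $R_{\le 1}$. Take a non-trivial linear combination of the four functions $\ell(w)/\ell(z)$ with $z \in P_1$ and $w \in P_c$, and multiply it by $\ell(p_1)\ell(q_1)$. The result is a non-zero bilinear form in $\bigl(\ell(p_1),\ell(q_1)\bigr)$ and $\bigl(\ell(p_c),\ell(q_c)\bigr)$. As a quadratic form it has rank $2$ or $4$, so it does not vanish on $\cQ$. Hence, for general $\ell_b$, $b \in M$, the four vectors $\sigma_{z,w}$ with $z \in P_1$ are linearly independent. They are supported on the pairs containing $1$. If $c = 1$ then there are no such vectors to consider.

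In either case, fix general $\ell_b$ for $b \in M$. Then (i) holds, and
\begin{equation}\label{eq:minor}
\ell_b(p_c)\ell_{b'}(q_c) \ne \ell_{b'}(p_c)\ell_b(q_c)
\end{equation}
for distinct $b, b' \in M$. Order $M$ cyclically and write $a+s$ for the $s$th successor of $a$. For each $a \in M$, let $p_a$ tend to the point $\Pi_a \cap \Pi_{a+1} \cap \Pi_{a+2}$ along a general line in $\Pi_a$, with linear parameter $\tau \to 0$. Writing $\mathbf{e}_{a,b}$ for the unit vectors, we have
\[ \tau\, \sigma_{p_a,w} \longrightarrow \mu\, \ell_{a+1}(w)\, \mathbf{e}_{a,a+1} + \mu'\, \ell_{a+2}(w)\, \mathbf{e}_{a,a+2}, \]
where $\mu$ and $\mu'$ are non-zero and independent of $w$. By~\eqref{eq:minor}, the two limits for $w \in P_c$ form a basis of $\langle \mathbf{e}_{a,a+1}, \mathbf{e}_{a,a+2}\rangle$. Letting $q_a$ tend to $\Pi_a \cap \Pi_{a+3} \cap \Pi_{a+4}$ gives in the same way a basis of $\langle \mathbf{e}_{a,a+3}, \mathbf{e}_{a,a+4}\rangle$.

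Since $|M| \ge 10$, the pairs $\{a,a+s\}$ with $a \in M$ and $1 \le s \le 4$ are distinct,, and none of them has the form $\{a',a'+5\}$. So the limit vectors, the vectors with $z \in P_1$ and $\one$ are linearly independent. Thus (iii) holds for small $\tau \ne 0$.

For (iv), we first arrange that there exist $\ell, \ell' \in \cQ$ with
\[ \ell(q_c) = 0 \ne \ell(p_c), \qquad \ell'(p_c) = 0 \ne \ell'(q_c). \]
If $c=1$, take any such $\ell$ and $\ell'$ that also vanish at $o$. If $c \ne 1$, choose $\ell_c, \ell, \ell' \in \cQ$ forming a system of affine coordinates, and let $p_c$ and $q_c$ have coordinates $(0,1,0)$ and $(0,0,1)$. Now suppose that the cubic form
\[ h \longmapsto h(p_c)h(q_c)\theta(h) + \beta h(p_c)^3 + \beta' h(q_c)^3 \]
vanishes on $\cQ$. Evaluating at $\ell$ and $\ell'$ gives $\beta = \beta' = 0$, and then $\theta = 0$. Thus the six functions involved, four of them linear, are linearly independent on~$\cQ$. Hence (iv) holds for general $\ell_b$, $b \in M$.
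\end{proof}

\subsection{Two configurations with the same equations}
Fix a choice as in Lemma~\ref{lemma:general}. For distinct $a,b,c$, the planes $\Pi_a$, $\Pi_b$, $\Pi_c$ meet in a single point $y_{abc}$, which lies on none of the other planes. Let $Z_0$ be the set of these $220$ points, and let
\[ Z = Z_0 \cup P_1 \cup \cdots \cup P_{12}, \qquad Z' = (Z \setminus \{q_1\}) \cup \{o\}. \]

Put $F = \ell_1 \cdots \ell_{12}$ and define
\[ f_{ab} = \frac{F}{\ell_a\ell_b}, \qquad L_{abc} = \frac{F}{\ell_a\ell_b\ell_c}. \]
The polynomial $L_{abc}$ vanishes at every point of $Z_0$ except $y_{abc}$. Hence the $L_{abc}$ form a basis of $R_{<10}$, and evaluation $R_{<10} \to \C^{Z_0}$ is bijective. The $f_{ab}$ vanish on $Z_0$. They are linearly independent, since only $f_{ab}$ is non-zero on the line $\Pi_a \cap \Pi_b$. Counting dimensions, we see that the polynomials in $R_{\le 10}$ vanishing on $Z_0$ are exactly the
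\[ f_\kappa = \sum_{\{a,b\} \in E} \kappa_{ab} f_{ab}, \qquad \kappa \in \C^E. \]

For a point $z$ lying on $\Pi_c$ and on none of the other planes, let $s_z \in \C^E$ have entry $1/\ell_b(z)$ at $\{c,b\}$ for each $b \ne c$, and entry $0$ on $E_c$. With the standard bilinear form on $\C^E$, we have
\begin{equation}\label{eq:value}
f_\kappa(z) = (F/\ell_c)(z)\, \langle \kappa, s_z \rangle .
\end{equation}
Let $\Lambda$ be the span of the $s_z$ for $z \in P_1 \cup \cdots \cup P_{12}$. Then
\[ V(Z) = \{ f_\kappa : \kappa \in \Lambda^\perp \}. \]

For $w \in P_c$, let $T_w$ be the automorphism of $\C^{E_c}$ that multiplies the entry at $\{a,b\}$ by $\ell_a(w)\ell_b(w)$. If $z \in P_a$ and $a \ne c$, then
\begin{equation}\label{eq:T}
T_w\bigl(s_z|_{E_c}\bigr) = \ell_a(w)\, \sigma_{z,w}.
\end{equation}

\begin{lemma}\label{lemma:stars}
The $24$ vectors $s_z$ spanning $\Lambda$ are linearly independent. Any vector in $\Lambda$ that vanishes on $E_c$ lies in the span of $s_{p_c}$ and $s_{q_c}$.
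\end{lemma}

\begin{proof}
By~\eqref{eq:T} and Lemma~\ref{lemma:general}(iii), the $22$ vectors $s_z|_{E_c}$ with $z \notin P_c$ are linearly independent. So if $\sum_z \lambda_z s_z$ vanishes on $E_c$, then $\lambda_z = 0$ for all $z \notin P_c$. This proves the second claim. Applying it for two values of $c$ proves the first.
\end{proof}

\begin{proposition}\label{prop:twins}
The configurations $Z$ and $Z'$ are admissible and satisfy $V(Z) = V(Z')$. No homothety sends $Z$ to $Z'$.
\end{proposition}

\begin{proof}
For $b \ge 2$, the condition $\ell_b \in \cQ$ says that
\[ \frac{1}{\ell_b(o)} + \frac{1}{\ell_b(p_1)} + \frac{1}{\ell_b(q_1)} = 0. \]
Thus $s_o + s_{p_1} + s_{q_1} = 0$, and replacing $q_1$ with $o$ does not change $\Lambda$. By~\eqref{eq:value}, $V(Z) = V(Z')$. By Lemma~\ref{lemma:stars}, this space has codimension $220+24$ in $R_{\le 10}$. Since $Z$ and $Z'$ contain $Z_0$, both are admissible.

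Let $\Pi$ be a plane parallel to $\Pi_c$ and distinct from it. By Lemma~\ref{lemma:general}(i), $\Pi$ meets each of the $55$ lines $\Pi_a \cap \Pi_b$ with $\{a,b\} \in E_c$ exactly once. Each point of $Z_0 \cap \Pi$ lies on three of these lines. Hence $\Pi$ contains at most $18 + 24 = 42$ points of $Z'$, whereas $\Pi_c$ contains $57$ points of $Z$. A homothety sending $Z$ to $Z'$ must therefore preserve every $\Pi_c$. It then fixes each point of $Z_0$, and so is the identity. This is impossible, as $Z \ne Z'$.
\end{proof}

\section{Proof of Theorem~\ref{thm:normal} for $d=3$ and $n=244$}\label{sec:first}

By Propositions~\ref{prop:criterion} and~\ref{prop:twins}, it remains to prove the following.

\begin{proposition}\label{prop:rigid}
The configuration $Z$ is rigid.
\end{proposition}

\begin{proof}
Let $v$ be a vertical tangent vector at $Z$. For each $c$, define $\xi^c \in \C^{E_c}$ by $\xi^c_{ab} = \partial \ell_c(y_{abc})$. Let $\kappa \in \Lambda^\perp$. By the product rule,
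\[ \partial f_\kappa(y) = \sum_{\{a,b\} \in E} \kappa_{ab} \sum_{e \ne a,b} \partial\ell_e(y)\, L_{abe}(y) \]
for all $y \in Z$. The unique polynomial in $R_{<10}$ taking these values on $Z_0$ is
\[ g = \sum_{\{a,b\} \in E} \kappa_{ab} \sum_{e \ne a,b} \xi^e_{ab}\, L_{abe}. \]
Since $v$ is vertical, $g$ agrees with $\partial f_\kappa$ on the rest of $Z$. That is,
\begin{equation}\label{eq:key}
\sum_{\{a,b\} \in E} \kappa_{ab} \sum_{e \ne a,b} \bigl( \xi^e_{ab} - \partial\ell_e(w) \bigr) L_{abe}(w) = 0
\end{equation}
for all $\kappa \in \Lambda^\perp$, all $c$ and all $w \in P_c$. Here $L_{abe}(w) = 0$ unless $c \in \{a,b,e\}$.

\smallskip
\emph{Step 1: each plane moves parallel to itself.} Fix $c$ and $w \in P_c$. Let $\kappa$ be any vector supported on $E_c$ and orthogonal to the $22$ vectors $s_z$ with $z \notin P_c$. Then $\kappa \in \Lambda^\perp$, and only the terms with $e = c$ contribute to~\eqref{eq:key}. Dividing by $(F/\ell_c)(w)$ we get
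\[ \sum_{\{a,b\} \in E_c} \kappa_{ab}\, \frac{\xi^c_{ab} - \partial\ell_c(w)}{\ell_a(w)\ell_b(w)} = 0. \]
Hence $T_w^{-1}\bigl(\xi^c - \partial\ell_c(w)\one\bigr)$ lies in the span of the $s_z|_{E_c}$. By~\eqref{eq:T},
\[ \xi^c = \partial\ell_c(w)\one + \sum_z \lambda_{z,w}\, \sigma_{z,w} \]
for some $\lambda_{z,w} \in \C$. Comparing the expressions for $w = p_c$ and $w = q_c$, we see from Lemma~\ref{lemma:general}(iii) that every $\lambda_{z,w}$ is zero. So there exists $\varepsilon_c \in \C$ such that
\begin{equation}\label{eq:parallel}
\partial\ell_c(y) = \varepsilon_c \qquad \text{for all $y \in Z \cap \Pi_c$.}
\end{equation}

\smallskip
\emph{Step 2: $\varepsilon_b$ depends linearly on $\ell_b$.} Fix $c$, write $P_c = \{w,w'\}$, and put $\eta_e = \varepsilon_e - \partial\ell_e(w)$. By~\eqref{eq:parallel} we have $\eta_c = 0$, so now only the terms with $c \in \{a,b\}$ contribute to~\eqref{eq:key}. For every $\kappa \in \Lambda^\perp$ we obtain
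\[ 0 = \sum_{b \ne c} \frac{\kappa_{cb}}{\ell_b(w)} \sum_{e \ne b,c} \frac{\eta_e}{\ell_e(w)}
= \langle \kappa, s_w \rangle \sum_{e \ne c} \frac{\eta_e}{\ell_e(w)} - \sum_{b \ne c} \kappa_{cb}\, \frac{\eta_b}{\ell_b(w)^2}. \]
Since $\langle \kappa, s_w\rangle = 0$, it follows that $\Lambda$ contains the vector with entry $\eta_b/\ell_b(w)^2$ at $\{c,b\}$ and entry $0$ on $E_c$. By Lemma~\ref{lemma:stars} this vector is $\alpha_w s_w + \beta_w s_{w'}$ for some $\alpha_w, \beta_w \in \C$.

Define a linear functional on $R_{\le 1}$ by $\theta_w(\ell) = \partial\ell(w) + \alpha_w \ell(w)$. We have shown that
\[ \varepsilon_b = \theta_w(\ell_b) + \beta_w\, \frac{\ell_b(w)^2}{\ell_b(w')} \qquad \text{for all $b \ne c$.} \]
Subtracting the same equation with $w$ and $w'$ swapped, we find from Lemma~\ref{lemma:general}(iv) that $\beta_w = 0$. Thus $\theta_w(\ell_b) = \varepsilon_b$ for all $b \ne c$.

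Any two of the $24$ functionals $\theta_w$ therefore agree on at least ten of the~$\ell_b$, and these span $R_{\le 1}$. So the $\theta_w$ are all equal to one functional $\theta$, and $\theta(\ell_b) = \varepsilon_b$ for every $b$.

\smallskip
\emph{Step 3: conclusion.} Let $\alpha = \theta(1)$. Then $\alpha_w = \alpha$ for each $w$, so
\[ \partial\ell(y) + \alpha \ell(y) = \theta(\ell) \qquad \text{for all $\ell \in R_{\le 1}$} \]
whenever $y \in P_1 \cup \cdots \cup P_{12}$. The same is true for $y = y_{abc}$, because, by~\eqref{eq:parallel}, the two sides agree on the basis $1, \ell_a, \ell_b, \ell_c$. Taking $\ell = t_1,t_2,t_3$ shows that $v_y + \alpha y$ is independent of $y \in Z$.
\end{proof}

\section{Proof of Theorem~\ref{thm:normal} in general}\label{sec:general}

We have found a lowest family $D$ of $244$ monomials in $t_1,t_2,t_3$ such that $B_D$ is not normal. Two steps extend this to all $d \ge 3$ and $n \ge 244$.

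\begin{itemize}
\item[(1)] \emph{Increasing $d$.} Regarded as a family in $t_1,\ldots,t_d$, the family $D$ is still closed under taking divisors. Let $\widetilde{B}_D$ be the coordinate ring of the corresponding open subset of $H_{244,d}$, and grade it by the total degree in the last $d-3$ coordinates of the points. Each generator $\Delta_{D'}/\Delta_D$ is homogeneous of non-negative degree. Its degree is zero exactly when $D'$ involves only $t_1,t_2,t_3$. So the degree zero part of $\widetilde{B}_D$ is $B_D$, and $\widetilde{B}_D$ is not normal.

\smallskip
\item[(2)] \emph{Increasing $n$.} Let $\Gamma$ be a subscheme at which $H_{n,d}$ is not normal, and let $y$ be a point outside its support. Disjoint union is a local analytic isomorphism from $\Hilb^n(\C^d) \times \C^d$ at $(\Gamma,y)$ to $\Hilb^{n+1}(\C^d)$ at $\Gamma \sqcup \{y\}$. It matches up the loci of reduced subschemes, and hence their closures. Normality can be tested on completed local rings, so $H_{n+1,d}$ is not normal at $\Gamma \sqcup \{y\}$.
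\end{itemize}

This proves Theorem~\ref{thm:normal}.

\section{Proof of Theorem~\ref{thm:radical}}\label{sec:radical}

Suppose first that $d=3$ and $n=6$. A lowest family consists of $1,t_1,t_2,t_3$ and two quadratic monomials. By Lemma~\ref{lemma:lowest}, every alternant has degree at least $7$. Let $\Delta$ be an alternant of degree $7$ and, in the notation of the example in Section~\ref{sec:intro}, let
\[ G = [1234]\,[1256]\,[3456]\, \Delta^{m-1}. \]
This is a non-zero element of $\bigcap_{i<j} I_{ij}^m$, homogeneous of degree $7m+2$.

Let $W$ be the group generated by the transpositions $(1,2)$, $(3,4)$ and $(5,6)$. Each of these negates two of the brackets and fixes the third. Hence $G$ is fixed by the operator
\[ \rho = \tfrac{1}{8} \sum_{\sigma \in W} \sgn(\sigma)^{m-1} \sigma. \]
The part of $J^m$ of degree $7m+2$ is spanned by elements $Au$, where $A$ is a product of $m$ alternants and $u \in S$ is a monomial of degree at most $2$. Since $\sigma A = \sgn(\sigma)^m A$, we have
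\[ \rho(Au) = \tfrac{1}{8}\, A \sum_{\sigma \in W} \sgn(\sigma)\, \sigma u. \]
The monomial $u$ involves at most two of the points, so it is fixed by one of the three transpositions. The sum is therefore zero. Thus $\rho$ annihilates the part of $J^m$ of degree $7m+2$, and so $G \notin J^m$.

Now let $d \ge 3$ and $n \ge 6$. From here on we write $x_i$ for the first coordinate of $y_i$. Regard $G$ as a polynomial in the first three coordinates of $y_1,\ldots,y_6$, and let
\[ G' = G \prod_{k=7}^n \prod_{i<k} (x_i - x_k)^m \;\in\; \bigcap_{i<j} I_{ij}^m. \]
Substitute $0$ for the last $d-3$ coordinates of $y_1,\ldots,y_6$, and $(k,0,\ldots,0)$ for $y_k$ when $k \ge 7$. Each alternant becomes an alternating polynomial in six points of $\C^3$, and $G'$ becomes $Gh$, where $h$ has non-zero constant term. If $G' \in J^m$ then $Gh$ lies in the corresponding ideal for $d=3$ and $n=6$. That ideal is homogeneous, so it contains the lowest homogeneous part of $Gh$, and hence contains $G$. This is a contradiction.

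Finally, the zero set of $J$ is the union of the diagonals, so the radical of $J$ is $\bigcap_{i<j} I_{ij}$. The case $m=1$ therefore shows that $J$ is not radical.

\section{Corollaries}\label{sec:corollaries}

\subsection{Polygraphs}
The \emph{polygraph} is the reduced subscheme of $(\C^d)^n \times (\C^d)^l$ consisting of all $(y_1,\ldots,y_n,a_1,\ldots,a_l)$ such that each $a_k$ is one of the $y_i$. Let $R(n,l)$ be its coordinate ring. The polygraph theorem of \cite{HaimanPolygraphs} states that if $d=2$ then $R(n,l)$ is a free module over $\C[x] = \C[x_1,\ldots,x_n]$. The next proof adapts Haiman's deduction of~\eqref{eq:Haiman} from this theorem.

\begin{corollary}
If $d \ge 3$ and $l \ge n \ge 6$ then $R(n,l)$ is not flat over $\C[x]$.
\end{corollary}

\begin{proof}
Suppose that it is flat. The projection forgetting $a_{n+1},\ldots,a_l$ has a section, given by setting these points equal to $y_1$. So $R(n,n)$ is a direct summand of $R(n,l)$ as an $S$-module.

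Let $N$ be the summand of $R(n,n)$ consisting of the functions alternating in $a_1,\ldots,a_n$. It is generated over $S$ by the $\Delta_D(a_1,\ldots,a_n)$, so restriction to the component $a_1 = y_1, \ldots, a_n = y_n$ maps $N$ onto $J$. This map is also injective: elements of $N$ vanish on the components where two of the $a_k$ coincide, and the remaining components are permuted transitively by permutations of the~$a_k$. Hence $J$ is flat over $\C[x]$.

Let $\delta = \prod_{i<j}(x_i-x_j) \in J$. For $i<j$, let $\delta_{ij} = \delta/(x_i-x_j)$, and let $\delta^{(i)}$ be the product of the factors of $\delta$ not involving $x_i$. Let $z_k$ be the $a$th coordinate of $y_k$, where $a \ge 2$. Expanding along the last column shows that the alternant of $\{1,t_1,\ldots,t_1^{n-2},t_a\}$ is congruent to $\pm(z_i-z_j)\delta^{(i)}$ modulo $x_i-x_j$. Since $\delta_{ij}(x_i-x_j) \in J$, it follows that $\delta_{ij}\delta^{(i)} I_{ij} \subseteq J$.

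Put $h = \sum_{i<j} \delta_{ij}\delta^{(i)}$. Each $x_i-x_j$ divides all but exactly one of the summands, so $h$ is coprime to $\delta$. By flatness, multiplication by $h$ is injective on $J/\delta J$. If $G \in \bigcap_{i<j} I_{ij}$ then $hG \in J$, so $h(\delta G) \in \delta J$. Hence $\delta G \in \delta J$, and $G \in J$. This contradicts Theorem~\ref{thm:radical}.
\end{proof}

\subsection{A second boundary divisor}
The non-reduced subschemes form an irreducible divisor in $H_{n,2}$, whose general point consists of one double point and $n-2$ simple points. When $d = 3$ there can be further divisors.

\begin{corollary}\label{cor:divisor}
The variety $H_{244,3}$ contains a divisor whose points are subschemes supported at a single point.
\end{corollary}

\begin{proof}
Let $B = B_D$, where $D$ is a lowest family with $\Delta_D(Z) \ne 0$. By Proposition~\ref{prop:rigid} and the proof of Proposition~\ref{prop:criterion}, we have $\dim B_0 = \dim Y = 3n-4$. Setting the elements of positive degree to zero embeds $\Spec B_0$ in $\Spec B$ as the locus fixed by scaling. The corresponding subschemes are supported at the origin. Their translates form a family of dimension $3n-1$, and its closure is the required divisor.
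\end{proof}

It follows that~\eqref{eq:Haiman} cannot be repaired by taking integral closures.

\begin{corollary}
Let $d=3$ and $n=244$. For all sufficiently large $m$, the ideal $\bigcap_{i<j} I_{ij}^m$ contains a non-zero form of smaller degree than every non-zero element of $J^m$. This form is not integral over $J^m$.
\end{corollary}

\begin{proof}
Let $e$ be the degree of a lowest family. By Lemma~\ref{lemma:lowest}, $J^m$ is contained in the $me$th power of the homogeneous maximal ideal of $S$, which is integrally closed. So it suffices to find a form of degree $me-1$.

The lowest alternants lie in the ring of translation-invariant polynomials, which is a polynomial ring in $3n-3$ variables. Since $\dim B_0 = 3n-4$, some $3n-3$ of them are algebraically independent. They become dependent modulo the translation-invariant linear form $\lambda = x_1+x_2-2x_3$. Hence some non-zero homogeneous polynomial in them, of degree $m_0$ say, is equal to $\lambda G$ with $G \ne 0$. The ideal $I_{ij}$ is generated by linear forms, so its powers are primary. As $\lambda \notin I_{ij}$, we get $G \in I_{ij}^{m_0}$ for all $i<j$. For $m \ge m_0$, take $G\Delta_D^{m-m_0}$ with $D$ lowest.
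\end{proof}

\subsection{Commuting matrices and secant varieties}
Let $C_{n,d}$ be the closure of the set of simultaneously diagonalizable $d$-tuples of $n \times n$ complex matrices. This is the principal component of the commuting variety.

\begin{corollary}
Let $d \ge 3$ and $n \ge 244$. Then $C_{n,d}$ is not normal. Nor is the variety of tensors of border rank at most $n$ in $\PP(\C^{d+1} \otimes \C^n \otimes \C^n)$.
\end{corollary}

\begin{proof}
Consider the open subset of $C_{n,d} \times \C^n$ where the vector is cyclic for the tuple. By the standard matrix description of the Hilbert scheme, taking the annihilator in $R$ of the vector makes this subset a principal $\GL_n$-bundle over $H_{n,d}$. The first claim now follows from Theorem~\ref{thm:normal}.

Write a tensor as a tuple $(M_0,\ldots,M_d)$ of $n \times n$ matrices. If $M_0$ is invertible, then the tensor has rank at most $n$ exactly when $M_0^{-1}M_1, \ldots, M_0^{-1}M_d$ are simultaneously diagonalizable. Taking closures, we see that the open subset $\det M_0 \ne 0$ of the variety of tensors of border rank at most $n$ is isomorphic to $\mathrm{PGL}_n \times C_{n,d}$. It is therefore not normal.
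\end{proof}

\end{document}
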